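\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Binary quartic forms with bounded discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of $\GL_2(\bZ)$-classes of irreducible integral binary quartic forms with $|\Delta|\le X$ and $|I|\le X^{2+\delta}$. Under Hall's conjecture, and so under the $abc$ conjecture, the second condition excludes no form once $X$ is large. As a consequence, the $2$-Selmer groups of elliptic curves ordered by minimal discriminant have average size $3$ in the corresponding range. The proof combines a mean square estimate for class numbers with a spacing argument for the tetrahedral and octahedral Klein forms attached to a pair of invariants.
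\end{abstract}

\maketitle

\section{Introduction}

Let
\[F(x,y)=a_4x^4+a_3x^3y+a_2x^2y^2+a_1xy^3+a_0y^4\]
have integer coefficients. Its basic invariants under $\GL_2(\bZ)$ are
\[I=12a_4a_0-3a_3a_1+a_2^2,\qquad J=72a_4a_2a_0+9a_3a_2a_1-27a_4a_1^2-27a_0a_3^2-2a_2^3.\]
Its discriminant is $\Delta=(4I^3-J^2)/27$, and its cubic resolvent is $x^3-3Ix+J$. Write $h(I,J)$ for the number of $\GL_2(\bZ)$-classes of irreducible forms with invariants $I$ and $J$.

Bhargava and Shankar \cite{BS} counted these classes by the height $H=\max\{|I|^3,J^2/4\}$. Counting by discriminant is harder, because $I$ and $J$ can be very large while $\Delta$ is small. Let $\mathcal M_{S_4}(X)$ be the number of classes with Galois group $S_4$ and $|\Delta|\le X$. Xiao \cite{X}, who treated the forms with $J=0$, singled out the estimation of $\mathcal M_{S_4}(X)$ from above as a challenge. One has $\mathcal M_{S_4}(X)\gg X^{5/6}$ by \cite{BS}, while the count of quartic rings \cite{Bha} and uniform bounds for Thue equations give $\mathcal M_{S_4}(X)\ll X$.

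Hall's conjecture, in the form which follows from the $abc$ conjecture, states that $|A^3-B^2|\gg_\ep |A|^{1/2-\ep}$ for integers with $A^3\ne B^2$. It predicts that every form with $0<|\Delta|\le X$ has $|I|\ll_\ep X^{2+\ep}$. We shall count the forms in this entire range unconditionally.

For $i=0,1,2$, let $M^{(i)}(X;Z)$ be the number of classes of irreducible forms with $4-2i$ real linear factors, $|\Delta|\le X$ and $|I|\le Z$. With $\mathrm B$ denoting Euler's beta function, put
\[c_0=\frac{\sqrt3\,\zeta(2)}{15\sqrt[3]{4}}\,\mathrm B\!\left(\tfrac12,\tfrac16\right),\qquad c_1=2\sqrt3\,c_0,\qquad c_2=2c_0 .\]
Our main theorem is the following.

\begin{theorem}\label{MT}
There is an absolute constant $\delta>0$ such that
\[M^{(i)}(X;Z)=c_iX^{5/6}+O\left(XZ^{-1/2}+X^{5/6-\delta}\right)\]
uniformly for $X^{1/3}\le Z\le X^{2+\delta}$. The same formula holds if only forms with Galois group $S_4$ are counted.
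\end{theorem}

We have not been able to remove the condition on $I$ unconditionally. A weak averaged form of Hall's conjecture is enough to remove it.

\begin{theorem}\label{MT2}
Suppose that, for some $\eta>0$, there are $O(X^{2/3-\eta})$ pairs of integers with $0<|A^3-B^2|\le X$ and $A>X^{2+\delta/2}$. Then for some $\eta'>0$ we have
\[\mathcal M_{S_4}(X)=\frac{(2+\sqrt3)\,\zeta(2)}{5\sqrt[3]{4}}\,\mathrm B\!\left(\tfrac12,\tfrac16\right)X^{5/6}+O\left(X^{5/6-\eta'}\right).\]
In particular, this formula follows from Hall's conjecture.
\end{theorem}

For an elliptic curve $E/\bQ$, let $\Delta_E$ and $c_4(E)$ be the usual invariants of a minimal model.

\begin{theorem}\label{Selmer}
The average of $\#\Sel_2(E)$ over the elliptic curves $E/\bQ$ with $|\Delta_E|\le X$ and $|c_4(E)|\le X^{2+\delta/2}$ tends to $3$ as $X\to\infty$. Thus, under Hall's conjecture, the average is $3$ for all elliptic curves ordered by minimal discriminant.
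\end{theorem}

Shankar, Shankar and Wang \cite{SSW} obtained the average $3$ in families ordered by conductor in which the size of the $j$-invariant is severely restricted. In Theorem \ref{Selmer} the $j$-invariant may exceed $X^5$. The work closest to ours is that of Chan and Koymans \cite{CK}. Building on Elkies \cite{Elk} and Young \cite{You}, they counted the elliptic curves with $|\Delta_E|\le X$ and $c_4(E)\le X^{8/3-\ep}$. This amounts to counting pairs $(I,J)$ without the weights $h(I,J)$.

The weights are a real obstacle. For $X^{4/3}\le I\le X^2$ the number of pairs is $O(X^{2/3+\ep})$ by \cite{CK}. Multiplying by the pointwise bound $X^{0.2785}$ of \cite{BSTTTZ} for $2$-torsion in cubic class groups gives far more than $X^{5/6}$. We use the following estimate instead. It has no condition on the height, in contrast with the second moment theorem of Bhargava, Shankar and Swaminathan \cite{BSS}.

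\begin{proposition}\label{mean square}
The sum of $h(I,J)^2$ over all pairs with $|\Delta|\le X$ and irreducible resolvent is $O_\ep(X^{1+\ep})$.
\end{proposition}

This is proved in Sections \ref{cubic} and \ref{class numbers}. By the Cauchy--Schwarz inequality it makes any set of $O(X^{2/3-\eta})$ pairs $(I,J)$ negligible, and two tasks remain. When $I\le X^{2/3}$ there are too many pairs for this, so in Section \ref{direct} we count the forms directly for $I\le X^{7/10}$. For larger $I$ we must save a power of $X$ over the bound of Chan and Koymans, which we do in Section \ref{Klein}. The theorems are deduced in Section \ref{proofs}.

Implied constants are absolute, except that they may depend on $\ep$ where it appears. The value of $\ep$ may change from line to line.

\section{The $2$-torsion in class groups of cubic fields}\label{cubic}

For an \'etale $\bQ$-algebra $K$, let $D_K$ be its discriminant and $h_2(K)$ the order of the $2$-torsion in its class group. The aim of this section is the following.

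\begin{proposition}\label{second moment}
The sum of $h_2(K)^2$ over cubic fields with $|D_K|\le X$ is $O(X^{1+\ep})$.
\end{proposition}

It suffices to treat the fields with $R^4\le|D_K|<2R^4$. Each is given by an integral binary cubic form $f$ of discriminant $D_K$. As in \cite{BSTTTZ}, we represent $2$-torsion classes by small elements which generate squares of ideals. For us these elements are binary quadratic forms. We shall fix two of them and count the possible $f$.

We identify the hyperbolic plane with the set of positive definite real binary quadratic forms $z$ of determinant one. Each $z$ defines a Hermitian norm on $\bC^2$. For a binary form $g$, let $\|g\|=\|g\|_z$ be its maximum modulus on the unit sphere. In bounded degree we have $\|gg'\|\asymp\|g\|\|g'\|$, and moving $z$ a bounded distance changes norms by bounded factors. The distance between two lines in $\bC^2$ is $|\det(e,e')|$, where $e,e'$ are unit vectors on them.

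For integral binary quadratic forms $\beta_1,\beta_2$, write
\[\Delta(x\beta_1+y\beta_2)=D_1x^2+2mxy+D_2y^2,\qquad n=D_1D_2,\]
and put $G=\beta_1\beta_2$ and $\Pi=\max\{|m|,|n|^{1/2}\}$. The resultant of $\beta_1,\beta_2$ is $(m^2-n)/4$. We call the pair \emph{regular} if $mn(m^2-n)\ne0$. In this case $\Delta(G)\neq0$.

\begin{definition}\label{attached}
An integral cubic form $f$ is \emph{attached} to a regular pair $(\beta_1,\beta_2)$ at $z$ if the following hold, with suitably large absolute implied constants.
\begin{enumerate}[(i)]
\item The form $f$ corresponds to the ring of integers of a cubic field $\bQ(\theta)$, where $f(\theta,1)=0$. Each $\beta_i(\theta,1)$ generates the square of a fractional ideal.
\item We have $\|G\|_z\ll R^{4/3}$.
\item There are linearly independent integral cubic forms $g_0=f,g_1,g_2,g_3$ and integral cubic forms $f_{jk}$ such that
\[g_jg_k\equiv ff_{jk}\pmod G,\qquad \|f_{jk}\|_z\ll R\qquad(0\le j,k\le3).\]
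\end{enumerate}
\end{definition}

Note that $f$ is coprime to $G$, so that $f_{00}=f$.

\begin{lemma}\label{existence}
The form $f$ of a cubic field $K$ with $|D_K|\asymp R^4$ is attached to $\gg(h_2(K)-1)(h_2(K)-2)$ regular pairs.
\end{lemma}

\begin{proof}
Real cubic forms of a given non-zero discriminant are equivalent under matrices of determinant $\pm1$. We may therefore choose $z$ so that $\|f\|\asymp R$ and the three zeros of $f$ are at mutual distance $\gg1$.

Let $\fb=(1,\theta)$, an ideal of norm $|f(1,0)|^{-1}$. For $k=2,3$, the ideal $\fb^k$ consists of the values at $(\theta,1)$ of the integral forms of degree $k$ (see \cite{Wood}). Let $\mathcal S\subset K^\times/K^{\times2}$ be the group of classes of positive norm which generate squares of ideals. It maps onto the $2$-torsion of the class group.

For $\alpha\in\mathcal S$ with $(\alpha)=\fc^2$, put $L=\fb\fc^{-1}$. Given $\zeta,\zeta'\in L$, there is a unique integral quadratic form $\beta_{\zeta,\zeta'}$ with value $\alpha\zeta\zeta'$ at $(\theta,1)$. Give $L$ the norm
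\[\|\zeta\|=\max_{\sigma:K\to\bC}\ |\alpha^\sigma|^{1/2}|\zeta^\sigma|\big/\|(\theta^\sigma,1)\|.\]
Since the zeros of $f$ are separated, $\|\beta_{\zeta,\zeta'}\|\ll\|\zeta\|\|\zeta'\|$. By Minkowski's theorem, the successive minima satisfy
\[\nu_1(L)\nu_2(L)\nu_3(L)\asymp\frac{|D_K|^{1/2}}{|f(1,0)|\prod_\sigma\|(\theta^\sigma,1)\|}\asymp\frac{R^2}{\|f\|}\asymp R .\]

Take three non-trivial classes with product $1$. Choose representatives with $\alpha_1\alpha_2\alpha_3=1$, and let $L_1,L_2,L_3$ be their lattices. The nine minima have product $\asymp R^3$. Hence, after a cyclic permutation of the classes,
\begin{equation}\label{cyclic}
\nu_1(L_1)\nu_2(L_2)\nu_3(L_3)\ll R .
\end{equation}

Let $\zeta_1$ be a shortest vector of $L_1$, and put $\beta_1=\beta_{\zeta_1,\zeta_1}$. No non-zero vector of $L_i$ gives a form of discriminant zero. For otherwise $\alpha_i$ would be a rational multiple of a square, and hence a square, since its norm is one.

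A non-zero rational linear functional of $\beta_{\zeta,\zeta}$, for $\zeta\in L_2$, has the shape $\operatorname{Tr}(\lambda\zeta^2)$ with $\lambda\ne0$. This ternary form is non-degenerate, so it does not vanish identically on any plane. The conditions $m\ne0$ and $m^2\neq n$ follow from the non-vanishing of at most three such functionals. So there is a bounded combination $\zeta_2$ of the first two minimal vectors of $L_2$ for which $\beta_1$ and $\beta_2=\beta_{\zeta_2,\zeta_2}$ form a regular pair. Condition (i) is clear, and (ii) follows from (\ref{cyclic}) because $\nu_3(L_3)\gg R^{1/3}$.

Let $\eta_1,\eta_2,\eta_3\in L_3$ be independent vectors of norm at most $\nu_3(L_3)$. As $\zeta_1\zeta_2\eta_j\in\fb^3$, it is the value at $(\theta,1)$ of an integral cubic form $g_j$. By (\ref{cyclic}), $g_j$ is $O(R)$ at unit vectors on the zeros of $f$. After subtracting an integer multiple of $f$, we have $\|g_j\|\ll R$. The sextic form $g_jg_k-G\beta_{\eta_j,\eta_k}$ vanishes at $(\theta,1)$, and has norm $O(R^2)$ by (\ref{cyclic}). By Gauss's lemma it equals $ff_{jk}$, with $f_{jk}$ integral of norm $O(R)$. Together with $f_{0k}=g_k$, this gives (iii).

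Finally, the pair $(\beta_1,\beta_2)$ determines the triple of classes up to cyclic order.
\end{proof}

\begin{lemma}\label{few cubics}
The number of forms $f$ attached to a given regular pair at some point of a given unit ball in the hyperbolic plane is
\[\ll R^{8/3+\ep}\,\Pi^{-2}\gcd(m^2,n).\]
\end{lemma}

\begin{proof}
We may use the norm at the centre of the ball, and assume that some $f$ exists. As $f$ has no rational zero, non-zero integer vectors have norm $\gg R^{-1/3}$. After a change of basis, the standard basis vectors have norm $O(R^{1/3})$ and $G(1,0)\ne0$. In particular the coefficients of $G$ are $R^{O(1)}$.

Let $E=\bQ[\omega]=\bQ[x]/G(x,1)$, a product of two quadratic \'etale algebras. A prime of $E$ not dividing $G(1,0)\Delta(G)$ corresponds to a maximal ideal $P$ of $\bZ[x]$ containing exactly one $\beta_i(x,1)$. The valuation of $f(\omega,1)$ there is the length of $\bZ[x]_P/(f,\beta_i)$. If $f\in P$, this length is also the valuation of $\beta_i(\theta,1)$ at a prime of $\bQ(\theta)$, because $\bZ[\theta]$ contains the ring of integers. So it is even. By genus theory,
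\[f(\omega,1)=\kappa\xi_0^2,\qquad \xi_0\in E^\times,\]
where $\kappa$ lies in a set of size $O(R^\ep)$ depending only on $G$. Fix $\kappa$. Then $\xi_0$ determines $f$. The elements $\xi_j=\xi_0g_j(\omega,1)/f(\omega,1)$ form a basis of $E$, and $\kappa\xi_j\xi_k=f_{jk}(\omega,1)$.

Let $\omega_1,\dots,\omega_4$ be the roots of $G(x,1)$. Using the corresponding homomorphisms $E\to\overline\bQ$, define linear forms $x_i(\xi)=\sqrt{\kappa^{(i)}}\,\xi^{(i)}$. Extend each place $v$ of $\bQ$ to $\overline\bQ$. On vectors and forms use the maximum norm if $v$ is finite, and the norm $z$ if $v=\infty$. Put $R_\infty=R$, and $R_v=1$ for finite $v$.

The three ways of splitting the roots into two pairs give three numbers
\[\pi_k=G(1,0)(\omega_i-\omega_{i'})(\omega_j-\omega_{j'}).\]
Up to sign these are $\sqrt n$ and $(m\pm\sqrt n)/2$. At each $v$, choose the splitting for which $|\pi_k|_v$ is least. Choose unit vectors $e_i=(\omega_i,1)/\lambda_i$ such that, for each of the two pairs $\{i,i'\}$,
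\[\|e_i-e_{i'}\|_v\ll d_{ii'}:=|\det(e_i,e_{i'})|_v .\]
For finite $v$ we take $\lambda_i\in\{1,\omega_i\}$. Here and in the next paragraph, the implied constants are $1$ at finite places.

Put $y_i=\lambda_i^{-3/2}x_i$, so that $y_i(\xi_j)y_i(\xi_k)=f_{jk}(e_i)$. For each pair let
\[\tau_\pm=\max_j|(y_i\pm y_{i'})(\xi_j)|_v .\]
Then $\tau_\pm\ll R_v^{1/2}$. In the basis $\xi_j$, the quadratic form $(y_i+y_{i'})(y_i-y_{i'})$ has matrix $(f_{jk}(e_i)-f_{jk}(e_{i'}))$. Gauss's lemma, or its archimedean analogue, gives $\tau_+\tau_-\ll R_vd_{ii'}$. Hence there is $\tau\in[d_{ii'},1]$ such that all the $\xi_j$ satisfy
\begin{equation}\label{box}
|(y_i+y_{i'})(\xi)|_v\ll R_v^{1/2}\tau,\qquad |(y_i-y_{i'})(\xi)|_v\ll R_v^{1/2}d_{ii'}/\tau .
\end{equation}
At a prime $p$ we can take $\tau$ in the value group of an extension of bounded degree, which leaves $O(1+v_p(\Delta(G)))$ choices. If $p\nmid\Delta(G)$ then $\tau=1$. At infinity we take $\tau$ to be a power of $2$, and there are $O(\log R)$ choices since $\prod_{i<j}d_{ij}\asymp|\Delta(G)|^{1/2}\|G\|^{-3}$. Altogether there are $O(R^\ep)$ choices for the numbers $\tau$, and we fix one which occurs.

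The conditions (\ref{box}) at the finite places define a subgroup $\Lambda$ of $E$. Those at infinity define a symmetric convex body $\mathcal C$. The set $\Lambda\cap\mathcal C$ contains $\xi_0,\dots,\xi_3$ for every $f$ under consideration. For a basis $b_1,\dots,b_4$ of $E$, the number $W=\det(x_i(b_k))$ has rational square, so $\prod_v|W|_v=1$. If the $b_k$ satisfy (\ref{box}) at $v$, then
\[|4W|_v\ll w_v:=R_v^2\,d_{ii'}d_{jj'}\prod_l|\lambda_l|_v^{3/2},\]
with constant $1$ for finite $v$. Thus $\Lambda$ is a lattice, and the volume of $\mathcal C$ relative to $\Lambda$ is $O(\prod_vw_v)$. Because $\Lambda\cap\mathcal C$ contains four independent vectors, its cardinality is also $O(\prod_vw_v)$.

It remains to compute this product. We have $\|G\|_v\asymp|G(1,0)|_v\prod_l|\lambda_l|_v$ and $\min_k|\pi_k|_v\asymp\|G\|_vd_{ii'}d_{jj'}$, with equality at finite places. The two largest $|\pi_k|_v$ are comparable, and are equal at finite places. Since $(\pi_1\pi_2\pi_3)^2=\Delta(G)$, the product formula gives
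\begin{align*}
\prod_vw_v&\asymp R^2\prod_v\|G\|_v^{1/2}\min_k|\pi_k|_v\\
&\ll R^2\|G\|_z^{1/2}\prod_v\big(\max_k|\pi_k|_v\big)^{-2}\ll R^{8/3}\,\frac{\gcd(m^2,n)}{\Pi^2}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{second moment}]
Fix a regular pair, and consider the set of $z$ with $\|G\|_z\ll R^{4/3}$. It is empty unless $Y=R^{4/3}/\Pi\gg1$. It has diameter $O(\log R)$, since at each of its points the zeros of $G$ are at mutual distance $R^{-O(1)}$.

The Jacobian $\beta_0$ of $\beta_1,\beta_2$ has norm $O(\|G\|_z)$, and its discriminant is a fixed non-zero multiple of $m^2-n$. One of $|n|$ and $|m^2-n|$ is at least $\Pi^2/2$. Therefore one of $\beta=\beta_0,\beta_1,\beta_2$ satisfies $\|\beta\|_z\ll Y|\Delta(\beta)|^{1/2}$. This places $z$ within distance $\log Y+O(1)$ of the point or geodesic associated with $\beta$. So our set is covered by $O(Y\log R)$ unit balls. By Lemma \ref{few cubics}, the number of forms attached to the pair at some $z$ is
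\begin{equation}\label{per pair}
\ll R^{4+\ep}\,\Pi^{-3}\gcd(m^2,n).
\end{equation}

The number of $\GL_2(\bZ)$-classes of regular pairs with given $D_1,m,D_2$ is $O(k\Pi^\ep)$, where $k^2$ is the largest square dividing $\gcd(D_1,2m,D_2)$. This is the bound of Venkov and Pall for representations of a binary form by a fixed ternary form; see \cite[Proposition 3.4]{ELMV}. Moreover
\[\sum_{0<|m|\le U}\ \sum_{k^2\mid 2m}k\sum_{0<|n|\le U^2}\gcd(m^2,n)\ll U^{3+\ep}.\]
Summing (\ref{per pair}) over dyadic ranges of $\Pi$, we find $O(R^{4+\ep})$ classes of triples $(f,\beta_1,\beta_2)$ with $f$ attached to $(\beta_1,\beta_2)$. Each $f$ has at most three automorphisms, and there are $O(R^4)$ fields. The result now follows from Lemma \ref{existence}.
\end{proof}

\section{Class numbers of binary quartic forms}\label{class numbers}

\begin{lemma}\label{h bound}
Suppose that $\Delta\ne0$. Let $K=\bQ[x]/(x^3-3Ix+J)$, and let $d$ be the largest integer with $d^2\mid I$ and $d^3\mid J$. Then $h(I,J)\ll|\Delta|^\ep d^2h_2(K)$.
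\end{lemma}

\begin{proof}
Let $\PGL_2$ act by $\gamma F=(\det\gamma)^{-2}F\circ\gamma$. The $\PGL_2(\bQ)$-orbits with invariants $I,J$ inject into $K^\times/K^{\times2}$ (see \cite{CF}). Integral forms give classes which are unramified outside $6\Delta$. So $O(|\Delta|^\ep h_2(K))$ rational orbits occur.

On the vertices of the tree of $\PGL_2(\bQ_p)$, let $\phi(\gamma)$ be the valuation of the content of $\gamma F$. The number of integral classes in the rational orbit of $F$ is at most $\prod_p\#\{\phi\ge0\}$. Along a line of the tree, $\phi$ has the shape $l\mapsto\min_i(v_p(a_i)+(2-i)l)$, so it is concave. Let $k$ be its maximum. Then $p^k\mid d$.

The set $\{\phi=k\}$ is connected. The neighbours within it of any of its vertices correspond to multiple roots of a non-zero quartic modulo $p$, so it is a path. If its length is $l$, then some integral representative has $p^{2l}\mid a_4$ and $p^l\mid a_3$, whence $p^{2l}\mid\Delta$. By concavity, $\phi$ falls by at least $1$ with each step away from the path. Therefore
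\[\#\{\phi\ge0\}\le(1+v_p(\Delta))(p+2)^k\le(1+v_p(\Delta))p^{2k}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{mean square}]
A cubic field has $O(N^{1+\ep})$ orders of index at most $N$, uniformly in the field \cite{DW}. Each order has $O(1)$ generators up to translation, by the uniform bound for Thue equations \cite{BSch}. So a field $K$ arises from $O((Y/|D_K|)^{1/2+\ep})$ integer pairs with $|4I^3-J^2|\le Y$, and from none unless $|D_K|\ll Y$. By Proposition \ref{second moment}, the sum of $h_2(K)^2$ over these pairs is $O(Y^{1+\ep})$.

The pairs $(I,J)$ and $(I/d^2,J/d^3)$ give the same field. By Lemma \ref{h bound}, the required sum is $\ll X^\ep\sum_dd^4(X/d^6)^{1+\ep}\ll X^{1+2\ep}$.
\end{proof}

The forms with reducible resolvent are those studied by Tsang and Xiao \cite{TX}. A crude bound will do for them.

\begin{lemma}\label{reducible}
The number of pairs $(I,J)$ with $0<|\Delta|\le X$ and reducible resolvent is $O(X^{1/2+\ep})$. The sum of $h(I,J)$ over these pairs satisfies the same bound.
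\end{lemma}

\begin{proof}
The resolvent is a translate of $x(x^2+ax+b)$, where $0<b^2|a^2-4b|\ll X$. For each $b$ there are $O(X^{1/2}/|b|)$ values of $a$, which gives the first claim. By genus theory $h_2(K)\ll X^\ep$. So the sum is $\ll X^\ep\sum_{d\ll X}d^2(X/d^6)^{1/2}$ by Lemma \ref{h bound}.
\end{proof}

\section{Enumerating forms with small $I$-invariant}\label{direct}

The main term comes from the following form of the counting theorem of Bhargava and Shankar. Put $\kappa_0=\zeta(2)/54$ and $\kappa_1=\kappa_2=\zeta(2)/27$.

\begin{lemma}\label{BS count}
Let $\Omega\subset\{(I,J)\in\bR^2:H\le Y,\ (-1)^i\Delta>0\}$ be defined by a bounded number of polynomial inequalities of bounded degree. The number of classes of irreducible forms with $4-2i$ real linear factors and invariants in $\Omega$ is $\kappa_i\operatorname{Area}(\Omega)+O(Y^{3/4+\ep})$.
\end{lemma}

\begin{proof}
For the whole region this is \cite[Theorem 2.1]{BS}, and the same proof applies. The condition $(I,J)\in\Omega$ replaces the regions in the averaging argument by semi-algebraic subsets of bounded complexity. The estimates for the cusp, for reducible forms, and for the projections in Davenport's lemma all pass to such subsets. The volume is proportional to the area of $\Omega$, by the change of measure formula in \cite[\S2.4]{BS}.
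\end{proof}

When $I$ is much larger than $|\Delta|^{1/3}$, the form is close to plus or minus the square of a real quadratic form. We cover these squares by thin boxes, in the manner of Elkies \cite{Elk}.

\begin{proposition}\label{near squares}
Let $X^{2/11}\le T\le X$. The number of classes of irreducible forms with $|\Delta|\le X$ and $T^2\le I\le4T^2$ is
\[\ll X^\ep\left(XT^{-1}+X^{2/3}T^{1/3}+T^{7/3}\right).\]
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the Euclidean norm of the coefficients. Put
\[\rho=\max\{X^{1/2}T^{-2},\,T^{-1/2}\},\]
and note that $\rho=o(T)$. A real matrix of determinant $\pm1$ takes $F$ to $ax^4+cx^2y^2\pm ay^4$. This form has $I=c^2\pm12a^2$ and $|\Delta|=16a^2(c^2\mp4a^2)^2$. It follows that it equals $cx^2y^2+O(\rho)$ with $|c|\asymp T$, or $a(x^2\pm y^2)^2+O(\rho)$ with $|a|\asymp T$.

By lattice reduction, each class therefore contains a form with
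\begin{equation}\label{square}
F(sx,y/s)=\pm q^2+O(\rho),\qquad\|q\|^2\ll T\ll|\Delta(q)|,
\end{equation}
where $q=q_2x^2+q_1xy+q_0y^2$ is real and $s\ge1$ is a power of $2$. Since $a_4\ne0$, we have $s^4\ll T$. Fix $s$ and the sign, and let $N_s$ be the number of integral forms satisfying (\ref{square}) with $a_4\neq0$. The forms $F(x+ky,y)$ with $|k|\le s^2$ are distinct, and they satisfy (\ref{square}) with larger constants. So it suffices to bound $s^{-2}N_s$. We claim that
\begin{align}
N_s&\ll T^{3+\ep}s^{-6}(1+\rho s^2)(1+\rho s^4),\label{first}\\
N_s&\ll T^{3+\ep}\rho^2s^6.\label{second}
\end{align}
If $\rho\ge1$, then (\ref{first}) gives $s^{-2}N_s\ll T^{3+\ep}\rho^2$. If $\rho<1$, we use (\ref{first}) for $s^4\ge\rho^{-2/3}$ and (\ref{second}) otherwise, and get $s^{-2}N_s\ll T^{3+\ep}\rho^{4/3}$. The proposition follows from these bounds.

We prove (\ref{first}). The forms $F(sx,y/s)$ lie in a lattice $L_4$ of covolume $1$, with a fundamental cell of diameter $O(s^4)$. If $\rho\gg s^4$, a comparison of volumes gives $N_s\ll T^3\rho^2$. We may thus assume that $\rho/s^4$ is small. Then $q_2^2\asymp s^4|a_4|$, and
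\[a_4\ll Ts^{-4},\qquad a_3\ll(T|a_4|)^{1/2},\qquad a_2\ll T .\]
The polynomial $a_3^3-4a_4a_3a_2+8a_4^2a_1$ vanishes at $\pm q^2$. Within $O(\rho)$ of that point its gradient is $O(|q_2|T^{3/2})$. Its value at $F$ is therefore $O(s^{-6}\rho|q_2|T^{3/2})$. Given $a_4,a_3,a_2$, this leaves $O(1+\rho s^{-4}T^{3/2}|a_4|^{-3/2})$ values of $a_1$. Summing, we get $O(T^{3+\ep}s^{-6}(1+\rho s^2))$ choices for the first four coefficients.

Suppose that two forms share these coefficients, and let $q,q'$ be as in (\ref{square}). As $|\Delta(q)|\gg T$, we have $\max\{|q_2|,|q_1|\}\gg T^{1/2}$. We choose the sign of $q'$ so that $q+q'$ has the same property. Multiplication by $T^{-1/2}(q+q')$, from quadratic forms to quartic forms modulo $\bR y^4$, is injective, and uniformly so by compactness. Hence $q-q'=O(\rho T^{-1/2})$. So there are $O(1+\rho s^4)$ values of $a_0$, proving (\ref{first}).

We turn to (\ref{second}). Put $\theta=(\rho/T)^{1/2}$ and $U=\theta^{-2/3}$, so that $U^2\le T$. For a real quadratic form $\omega$ of norm $1$, define convex bodies
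\begin{align*}
\mathcal P_\omega&=\{u\omega+r:|u|\le1,\ \|r\|\le\theta\},\\
\mathcal Q_\omega&=\{u\omega^2+\omega r+w:|u|\le1,\ \|r\|\le\theta,\ \|w\|\le\theta^2\},
\end{align*}
where $r$ is quadratic and $w$ is quartic. Their volumes are $\asymp\theta^2$ and $\asymp\theta^6$. The form in (\ref{square}) lies in $CT\mathcal Q_\omega$, for an absolute constant $C$, whenever $\omega$ is within $\theta$ of $q/\|q\|$. Thus
\[N_s\ll\theta^{-2}\int\#(L_4\cap CT\mathcal Q_\omega)\,d\omega .\]

Let $L_2=s^2\bZ x^2+\bZ xy+s^{-2}\bZ y^2$, and let $\lambda_1\le\lambda_2\le\lambda_3$ be its minima with respect to $U\mathcal P_\omega$. Their product is $\asymp1$. The six products of pairs from a reduced basis span $L_4$, and they lie in $O(\lambda_i\lambda_j)T\mathcal Q_\omega$. By Minkowski's second theorem,
\[\#(L_4\cap CT\mathcal Q_\omega)\ll T^5\theta^6\prod_{i\le j}\max\{1,\lambda_i\lambda_j\}\ll T^5\theta^6\left(\lambda_1^{-3}+\lambda_3^3\right).\]
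The last step follows on treating $\lambda_2\ge1$ and $\lambda_2<1$ separately.

The norm with unit ball $U\mathcal P_\omega$ is $\asymp U^{-1}(\|g\|+\theta^{-1}\|g\wedge\omega\|)$. Its dual is $\asymp U(|g\cdot\omega|+\theta\|g\|)$. For fixed $g$, the inverse cube of either has integral $O(\|g\|^{-3})$ over the sphere. Also $\lambda_3^{-1}$ is comparable with the first minimum of the dual lattice $L_2^*$. Therefore
\[\int\left(\lambda_1^{-3}+\lambda_3^3\right)d\omega\ll\sum_{\substack{g\in L_2\cup L_2^*\\0<\|g\|\ll U}}\|g\|^{-3}\ll s^6\log T .\]
Since $T^5\theta^4=T^3\rho^2$, this proves (\ref{second}).
\end{proof}

\section{Klein forms and pairs of invariants}\label{Klein}

Let $\mathcal A(T,X)$ be the set of integer pairs $(A,B)$ such that
\[T^2\le A\le4T^2,\qquad B>0,\qquad 0<|A^3-B^2|\le X,\]
and $x^3-3Ax+2B$ is irreducible.

\begin{proposition}\label{pairs}
There is an absolute constant $\eta>0$ such that $\#\mathcal A(T,X)\ll X^{2/3-\eta/5}$ whenever $X^{7/20}\ll T\le X^{1+\eta/2}$.
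\end{proposition}

Young \cite[Theorem 1.1]{You} proved, without the irreducibility condition, that
\begin{equation}\label{Young}
\#\mathcal A(T,X)\ll XT^{-1}+T^{1+\ep}.
\end{equation}
We shall take $\eta\le1/100$, so (\ref{Young}) settles the case $T\le X^{3/5}$. From now on, assume that $X$ is large and that $T=X^\tau$ with $3/5\le\tau\le1+\eta/2$.

Consider the polynomials
\begin{align*}
P_4(x)&=x^4-6Ax^2+8Bx-3A^2,\\
P_6(x)&=x^6-15Ax^4+40Bx^3-45A^2x^2+24ABx+27A^3-32B^2 .
\end{align*}
They are Klein forms (see \cite{BD}). The first is Mordell's quartic, which has $I(P_4)=0$ and is the main tool in \cite{CK}. The second is the sextic covariant of $y(x^3-3Axy^2+2By^3)$.

Put $t=\sqrt A$ and $e=B-t^3$, so that $e\ll XT^{-3}$. Expanding at $t$ gives
\begin{equation}\label{expansion}
\begin{split}
P_4(t+y)&=y^4+4ty^3+8ey+8et,\\
P_6(t+y)&=y^6+6ty^5+40ey^3+120ety^2+144et^2y-32e^2 .
\end{split}
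\end{equation}
We call the fractional part of $t$ the \emph{phase} of $(A,B)$, and put $Q_k(x)=P_k(x+\lfloor t\rfloor)$. Each of the monic integer polynomials $Q_4,Q_6$ determines $(A,B)$. If two pairs have nearby phases, then by (\ref{expansion}) the difference of their polynomials $Q_k$ is unusually small there. We use this twice: first to confine most phases to a set of small measure, and then to show that they cannot crowd together in that set.

\subsection{Confining the phases}

\begin{lemma}\label{KM lemma}
There is $\alpha_0>0$ with the following property. Let $k\le6$, and let $\sigma_0,\dots,\sigma_{k-1}>0$ satisfy $\sigma_0\cdots\sigma_{r-1}\le\mu\le1$ for $1\le r\le k$. Consider the $\gamma\in[0,1]$ for which some non-zero $D\in\bZ[x]$ of degree less than $k$ has $|D^{(j)}(\gamma)|\le\sigma_j$ for all $j<k$. These form a set of measure $O(\mu^{\alpha_0})$.
\end{lemma}

\begin{proof}
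We use the following case of the non-divergence theorem of Kleinbock and Margulis \cite[Proposition 3.2 and Theorem 5.2]{KM}. Let $g:\bR\to\GL_k(\bR)$ be a polynomial map of bounded degree. Suppose that, for every non-zero subgroup $\Gamma\subset\bZ^k$, the covolume of $g(\gamma)\Gamma$ is $\gg1$ for some $\gamma\in[0,1]$. Then the set of $\gamma\in[0,1]$ for which $g(\gamma)\bZ^k$ has a non-zero vector shorter than $\epsilon$ has measure $O(\epsilon^c)$, for a fixed $c>0$.

Take $g(\gamma)D=(\mu^{1/k}D^{(j)}(\gamma)/\sigma_j)_{j<k}$. If $\Gamma$ has rank $r$, then projecting to the first $r$ coordinates shows that the covolume is at least the modulus of the Wronskian of a basis. This is a non-zero integer polynomial of bounded degree, so its maximum modulus on $[0,1]$ is $\gg1$. Now take $\epsilon\asymp\mu^{1/k}$.
\end{proof}

Put $\lambda_0=X^{-13/20}$. Call a pair \emph{isolated} if no other pair has phase within $\lambda_0$ of its own. There are $O(X^{13/20})$ isolated pairs.

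Suppose that a pair is not isolated, and let $\gamma\in[0,1]$ be within $\lambda_0$ of its phase. Take $k=4$ if $\tau\le9/10$, and $k=6$ otherwise. The difference $D$ between its polynomial $Q_k$ and that of a neighbour is non-zero and has degree less than $k$. By (\ref{expansion}) we have $D^{(j)}(\gamma)\ll X^{b_j}$, where
\[
\begin{array}{c|cccccc}
&b_0&b_1&b_2&b_3&b_4&b_5\\ \hline
k=4&1-2\tau&\tau-1.3&\tau-0.65&\tau\\
k=6&0.35-\tau&1-\tau&-0.8&\tau-1.3&\tau-0.65&\tau
\end{array}
\]
In each row, every partial sum $b_0+\dots+b_{r-1}$ is at most $-1/20$. By Lemma \ref{KM lemma}, all such $\gamma$ lie in a set of measure $O(X^{-\alpha})$, where $\alpha=\alpha_0/20$.

We now fix $\eta=\min\{\alpha/2,1/100\}$, and divide $[0,1)$ into equal intervals of length
\[\lambda\asymp X^{-2/3-\eta}.\]
The number of these intervals which contain a phase is
\begin{equation}\label{occupied}
\ll X^{13/20}+X^{-\alpha}\lambda^{-1}\ll X^{2/3-\eta}.
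\end{equation}

\subsection{Pairs with very close phases}

In each interval $\mathcal I$ containing a phase, choose one pair, with quartic $Q_4$. Any other pair with phase in $\mathcal I$ has quartic $Q_4+D$, where $D=d_3x^3+d_2x^2+d_1x+d_0$ is a non-zero integer polynomial. In view of (\ref{occupied}), Proposition \ref{pairs} follows from the next lemma.

\begin{lemma}
The number of $(\mathcal I,D)$ arising in this way is $O(X^{2/3-\eta/4+\ep})$.
\end{lemma}

\begin{proof}
By (\ref{expansion}), throughout $\mathcal I$ we have
\begin{equation}\label{D small}
D\ll\sigma:=T\lambda^3+XT^{-2},\qquad D'\ll T\lambda^2,\qquad D''\ll T\lambda,\qquad D'''\ll T .
\end{equation}
Note that $\sigma$ and $T\lambda^2$ are $o(1)$. Let $n=d_2^2-3d_1d_3$, and let $\Delta(D)$ be the discriminant of $D$ as a binary cubic form. Both are invariant under translation, so
\[n\ll T^2\lambda^2,\qquad\Delta(D)\ll\sigma^2T^2 .\]

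We also need a consequence of $I(Q_4)=I(Q_4+D)=0$. Suppose that $D=d_3y^3+\nu y^2$, where $y=x-r$ and $r\in\bQ$. Expanding at $r$ gives
\begin{equation}\label{linear}
3d_3Q_4'(r)=\nu Q_4''(r)+\nu^2 .
\end{equation}
Here $Q_4'(r)\ne0$, because $P_4'=4(x^3-3Ax+2B)$ is irreducible.

\smallskip
\emph{Case 1: $n\Delta(D)\ne0$.} There are $O(\sigma^2T^2)$ possibilities for the $\GL_2(\bZ)$-class of $D$, by \cite{Shi}. In each class fix one of our polynomials. Up to integer translation and a bounded ambiguity, any other is determined by an integer vector of size $X^{O(1)}$ at which the Hessian of the fixed one takes the value $n$. The Hessian has non-zero discriminant, so there are $O(X^\ep)$ such vectors for each $n$.

The polynomial $D'$ has discriminant $4n$. Hence the set of real $x$ with $D'(x)\ll T\lambda^2$ has measure $O(T\lambda^2|n|^{-1/2})$. All integer translates of $D$ together therefore account for $O(T\lambda|n|^{-1/2})$ of the $(\mathcal I,D)$. Summing over $n$, the contribution is
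\[\ll X^\ep\sigma^2T^4\lambda^2\ll X^\ep\left(T^6\lambda^8+X^2\lambda^2\right)\ll X^{2/3-2\eta+\ep}.\]

\emph{Case 2: $n\ne0$ and $\Delta(D)=0$.} Now $D=(px-q)^2(p'x-q')$ with integer coefficients, where $p>0$ and $\gcd(p,q)=1$. With $y=x-q/p$ we have $D=d_3y^3+\nu y^2$, where $\nu=p(p'q-pq')$ and $\nu^2=n$. By (\ref{linear}), $D$ is determined by $\mathcal I$, $q/p$ and $\nu$.

The identity $\nu y^2=3D-yD'$ shows that on $\mathcal I$,
\[y\ll(\sigma/|\nu|)^{1/2}+T\lambda^2/|\nu|=o(1).\]
As $p\mid\nu$, there are $O(|\nu|^{1+\ep})$ fractions $q/p$ for each $\nu$. The contribution is
\[\ll X^\ep\sum_{0<|\nu|\ll T\lambda}\left(\frac{(\sigma|\nu|)^{1/2}}{\lambda}+T\lambda\right)\ll X^\ep\left((XT\lambda)^{1/2}+T^2\lambda^2\right)\ll X^{2/3-\eta/4+\ep}.\]

\emph{Case 3: $n=0$.} If $d_3=0$ then $d_2=0$, and (\ref{D small}) forces $D=0$. So $D=d_3(x-q/p)^3+c$, with $d_3\ne0$ and $q/p$ in lowest terms. By (\ref{linear}), $c\ne0$. On $\mathcal I$ we have $x-q/p\ll\lambda(T/|d_3|)^{1/2}=o(1)$. Hence $c\ll\sigma':=\sigma+T^{3/2}\lambda^3$.

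As $d_1\in\bZ$, we can write $3d_3=ap^2$ with $a\in\bZ$. As $d_0\in\bZ$, the number $b=3pc$ is a non-zero integer with $b\equiv aq^3\pmod p$. Given $a,b,p$, there are $O(p^\ep\gcd(b,p))$ values of $q$, and then $O(T^{1/2}|a|^{-1/2}p^{-1})$ intervals. Summing over $0<|a|\ll T/p^2$ and $0<|b|\ll p\sigma'$, and then over $p$, we obtain
\[\ll X^\ep T\sigma'\ll X^\ep\left(XT^{-1}+T^{5/2}\lambda^3\right)\ll X^{1/2+\ep}.\qedhere\]
\end{proof}

\section{Proof of Theorems \ref{MT}--\ref{Selmer}}\label{proofs}

\subsection{Proof of Theorem \ref{MT}}

The region $0<x^3-y^2\le1$ has area $\frac25\mathrm B(\frac12,\frac16)$, and the region $0<y^2-x^3\le1$ has $\sqrt3$ times this area (see \cite[\S4]{CK}). Substituting $I=3x/\sqrt[3]4$ and $J=3\sqrt3\,y$, we get
\[\kappa_i\operatorname{Area}\{0<(-1)^i\Delta\le X\}=c_iX^{5/6}.\]
For $Z\ge X^{1/3}$, the part of this region with $|I|>Z$ has area $O(XZ^{-1/2})$. So Lemma \ref{BS count} gives
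\[M^{(i)}(X;Z)=c_iX^{5/6}+O\left(XZ^{-1/2}+X^{9/11+\ep}\right)\qquad(X^{1/3}\le Z\le X^{4/11}).\]

It remains to bound the number of classes with $|I|>X^{4/11}$. For large $X$ these have $I>0$, and we split them into ranges $T^2\le I\le4T^2$. By Proposition \ref{near squares}, the ranges with $T\le X^{7/20}$ contribute $O(X^{9/11+\ep})$.

Let $\eta$ be as in Proposition \ref{pairs}, put $\delta=\eta/11$, and suppose that $X^{7/10}\le I\le X^{2+\delta}$. The forms with reducible resolvent are negligible, by Lemma \ref{reducible}. For the others, $(4I,4|J|)$ lies in $\mathcal A(2T,432X)$. By Proposition \ref{pairs} there are $O(X^{2/3-\eta/5}\log X)$ such pairs $(I,J)$. By Proposition \ref{mean square} and the Cauchy--Schwarz inequality, they contribute
\begin{equation}\label{Cauchy}
\sum h(I,J)\ll\left(X^{2/3-\eta/5}\right)^{1/2}X^{1/2+\ep}\ll X^{5/6-\delta}.
\end{equation}
This proves the formula.

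An irreducible form whose Galois group is not $S_4$ has reducible resolvent or square discriminant. It remains only to consider the second possibility with $|I|\le X^{4/11}$. The equation $4I^3=J^2+27w^2$ has $O(X^\ep)$ solutions for each $I$. By Proposition \ref{mean square} and the Cauchy--Schwarz inequality, these account for $O(X^{15/22+\ep})$ classes. \qed

\subsection{Proof of Theorem \ref{MT2}}

Take $Z=X^{2+\delta}$ in Theorem \ref{MT}. By hypothesis there are $O(X^{2/3-\eta})$ pairs $(I,J)$ with $0<|\Delta|\le X$ and $I>Z$. Proposition \ref{mean square} has no condition on the height, so these contribute $O(X^{5/6-\eta/2+\ep})$, as in (\ref{Cauchy}). The constant in the theorem is $c_0+c_1+c_2$. \qed

\subsection{Proof of Theorem \ref{Selmer}}

Fix a large number $C$. The curves with $|\Delta_E|\le X$ and $|c_4(E)|\le CX^{1/3}$ fall into finitely many families according to their behaviour at $2$ and $3$. In each family the invariants range over the weighted dilates of a fixed bounded semi-algebraic region.

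The proof of \cite[Theorem 3.1]{BS} applies to such regions. The count with finitely many congruence conditions is obtained as in Lemma \ref{BS count}. The uniformity estimate is an upper bound, so it passes to subregions. The local masses do not depend on the region. Hence the average of $\#\Sel_2(E)$ over these curves tends to $3$. Their number is $\gg X^{5/6}$, uniformly in $C$.

Now consider the curves with $CX^{1/3}<|c_4(E)|\le X^{2+\delta/2}$. Those with a rational point of order $2$ number $O(X^{1/2+\ep})$ by Lemma \ref{reducible}, and each has $\#\Sel_2(E)\ll X^\ep$. The others number
\begin{equation}\label{tail}
O\left(C^{-1/2}X^{5/6}+X^{5/6-\delta}\right),
\end{equation}
by (\ref{Young}) and Proposition \ref{pairs}. By \cite[Theorem 3.5]{BS}, their non-trivial Selmer elements give distinct classes of irreducible integral quartic forms with $|\Delta|\ll X$ and $|I|\asymp|c_4(E)|$. Applying Theorem \ref{MT} at the two ends of the range for $I$ shows that the number of these classes is also bounded by (\ref{tail}). We let $X\to\infty$ and then $C\to\infty$ to complete the proof. \qed

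\end{document}
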